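# Modified scattering for the defocusing nonlinear Schrödinger equation at every long-range power

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $i\partial_tu+\frac12\Delta u=|u|^{2\sigma}u$ on $\mathbb R^d$ for all $d\ge1$ and all $0<\sigma<1/d$, the range below the critical power of long-range scattering. We find an open set of smooth, non-vanishing data, of arbitrary mass, whose solutions behave like free waves multiplied by an explicit phase with $\lfloor 1/(d\sigma)\rfloor$ terms. These solutions are in one-to-one correspondence with their asymptotic profiles. We also construct solutions with Gaussian or compactly supported profiles. Neither analyticity nor small amplitude is assumed. The proofs view the solution as an expanding gas and adapt the time-weighted energy method that Shkoller & Sideris introduced for the compressible Euler equations.

## 1. Introduction

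Our subject is the large-time behavior of solutions to
$$
i\partial_tu+\tfrac12\Delta u=|u|^{2\sigma}u,\qquad x\in\mathbb R^d,\qquad 0<\kappa:=d\sigma<1. \tag{1.1}
$$
By Tsutsumi [21], every $L^2$ datum generates a unique solution in $C(\mathbb R;L^2)\cap L^{4(\sigma+1)/\kappa}_{\rm loc}(\mathbb R;L^{2\sigma+2})$, and its $L^2$ norm is conserved. The word *solution* always refers to this one.

For $\kappa>1$, localized solutions approach free waves [22]. For $\kappa\le1$ no nontrivial solution does so (see Barab [2]). At the critical value $\kappa=1$, a logarithmic phase correction restores scattering. This was shown for the final-state problem by Ozawa [17] and Ginibre & Ozawa [8], and for the Cauchy problem with $d\le3$ by Hayashi & Naumkin [13]. Cazenave & Naumkin [7] treated the critical Cauchy problem in all dimensions, for non-vanishing data with a large quadratic phase.

For $\kappa<1$ the phase correction grows like a power of $t$, and perturbative arguments lose derivatives. Ginibre & Velo [9] developed an amplitude–phase method with successive corrections for Hartree equations, whose nonlinearity is smoothing. For local nonlinearities, Hayashi, Kaikina & Naumkin [12] obtained one-dimensional asymptotics in analytic classes. Carles, Carrapatoso & Hillairet [4] proved that the rescaled density has a weak limit, a statement which does not describe the phase.

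Two recent preprints, which we cite from memory, address the final-state problem. Kawamoto & Mizutani [15] allow large profiles with zeros when $d=1$ and $\sigma$ is near $1$. Shen & Wu [18] allow every $\kappa<1$ for small, non-vanishing, analytic profiles. We know of no earlier description of the solutions from an open, non-analytic class of Cauchy data throughout the range $\kappa<1$.

We give such a description here, and we solve the final-state problem for large smooth profiles. The method comes from gas dynamics. Had\v{z}i\'c & Jang [11] proved the stability of the expanding affine flows of Sideris [20] for $\gamma\le\frac53$. Shkoller & Sideris [19] removed this restriction. They divided the equation by a power of time which eliminates an anti-damping term, allowed part of the top-order energy to degenerate, and recovered the lost lower-order bounds by integrating the velocity in time. We carry out the same three operations for (1.1).

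### 1.1 The Schrödinger equation as an expanding gas

For $t>0$ write
$$
u(t,x)=t^{-d/2}e^{i|x|^2/2t}\,\psi(t,y),\qquad y=x/t .
$$
Then (1.1) is the case $\nu=1$ of
$$
i\partial_t\psi+\frac1{2t^2}\Delta\psi=\nu t^{-\kappa}|\psi|^{2\sigma}\psi . \tag{1.2}
$$
Other values $\nu\in(0,1]$ arise in one scaling argument. Unless stated otherwise, $\nu=1$.

If $\psi=e^f$ with $f=a+iS$, then (1.2) reads
$$
\mathcal R(f):=\partial_tf-\frac i{2t^2}(\Delta f+\nabla f\cdot\nabla f)+i\nu t^{-\kappa}e^{2\sigma a}=0,
$$
where the dot product is bilinear. The real and imaginary parts are
$$
\begin{aligned}
&\partial_ta+t^{-2}\big(\nabla S\cdot\nabla a+\tfrac12\Delta S\big)=0,\\
&\partial_tS+\tfrac12t^{-2}\big(|\nabla S|^2-|\nabla a|^2-\Delta a\big)+\nu t^{-\kappa}e^{2\sigma a}=0 .
\end{aligned}\tag{1.3}
$$
These are the Euler equations with density $\rho=e^{2a}$, exponent $\gamma=1+\sigma$ and a quantum pressure, written in an expanding frame. Two time weights occur throughout:
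$$
\theta(t)=t^{1-\kappa/2},\qquad \varepsilon(t)=t^{-1-\kappa/2}=\frac{\theta}{t^2}=\frac{t^{-\kappa}}{\theta}.
$$
The weight $\varepsilon$ is the size of the sound speed in the variable $y$. It is integrable on $[1,\infty)$ for every $\kappa>0$.

### 1.2 The non-vanishing condition

The nonlinearity is not smooth at $\psi=0$. Following [7], we first work with functions that are bounded below by a power of $\langle y\rangle=(1+|y|^2)^{1/2}$. Fix a real $n>d/2$, put $r=\lfloor d/2\rfloor+1$ and $\omega=\langle y\rangle^{-n}$, and define
$$
\|h\|_j=\|h\|_{L^\infty}+\sum_{r\le|\alpha|\le j}\|\partial^\alpha h\|_{L^2},\qquad
[h]_j=\|\operatorname{Re}h\|_j+\theta^{-1}\|\operatorname{Im}h\|_j .
$$
Let $\mathcal X$ be the Fréchet space of smooth complex functions with $\|h\|_j<\infty$ for all $j$, and let
$$
\mathcal P=\{\omega e^F:F\in\mathcal X\}\subset L^2\cap L^\infty .
$$

**Definition 1.** A solution is *regular* if, for some $T\ge1$, we have $\psi=\omega e^F$ on $[T,\infty)$ with $F\in C^1([T,\infty);\mathcal X)$ and $\sup_{t\ge T}[F]_j<\infty$ for every $j$.

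### 1.3 Asymptotic solutions

Let $J=\lfloor1/\kappa\rfloor$ and $\delta_0=\min\{\kappa/2,\ (J+1)\kappa-1\}>0$. Given $\varphi=e^{a_0+iS_0}$, define recursively for $1\le j\le J$
$$
c_j=\tfrac12\sum_{i=1}^{j-1}\nabla s_i\cdot\nabla s_{j-i}+\Big(\text{coefficient of }z^{j-1}\text{ in }\exp\big(2\sigma\textstyle\sum_{i=0}^{j-1}a_iz^i\big)\Big),
$$
and, whenever $j\kappa<1$,
$$
s_j=-\frac{c_j}{1-j\kappa},\qquad a_j=\frac1{j\kappa}\Big(\tfrac12\Delta s_j+\sum_{i=1}^j\nabla s_i\cdot\nabla a_{j-i}\Big).
$$
The phase correction and the asymptotic solution are
$$
\Phi=\sum_{j\ge1,\ j\kappa<1}s_j\,t^{1-j\kappa}-\mathbf 1_{\{J\kappa=1\}}\,c_J\log t,\qquad
f^\varphi=a_0+\sum_{j\ge1,\ j\kappa<1}a_j\,t^{-j\kappa}+i(S_0+\Phi). \tag{1.4}
$$
The phase $\Phi$ depends only on $|\varphi|$. Its first term is $-|\varphi|^{2\sigma}t^{1-\kappa}/(1-\kappa)$.

**Lemma 1.** *If $\varphi\in\mathcal P$ and $0<\delta<\delta_0$, then $\theta\,[\mathcal R(f^\varphi)]_j\lesssim t^{-1-\delta}$ for all $j$ and all $t\ge1$.*

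*Proof.* The space $\mathcal X$ is an algebra, stable under differentiation and exponentiation, and it contains $\nabla a_0$ and $e^{2\sigma a_0}$ (see Section 2). Hence $c_j,s_j,a_j\in\mathcal X$ for $j\ge1$. Insert (1.4) into (1.3).

In the first equation, the definition of $a_j$ cancels the terms of order $t^{-1-j\kappa}$ with $j\kappa<1$. The remaining terms, including those containing $S_0$ or $\log t$, are $O(t^{-2}\log 2t)$.

In the second equation, $\partial_t\Phi=-\sum_{j\le J}c_jt^{-j\kappa}$ cancels the terms of order $t^{-j\kappa}$ with $j\le J$. What remains is $O(t^{-(J+1)\kappa}+t^{-1-\kappa}\log 2t)$. $\square$

**Remark 1.** One correction is not enough when $\kappa\le\frac12$. Indeed, an integration by parts gives
$$
\int|\varphi|^2c_2\,dy=\Big(\frac12+\frac{1-\kappa}d\Big)\int|\varphi|^2|\nabla s_1|^2dy>0 .
$$

### 1.4 Main results

Put $k_0=2\lceil n\rceil+2r+7$.

**Theorem 1 (Modified scattering).** *Let $d\ge1$, $0<\sigma<1/d$, $n>d/2$ and $0<\delta<\delta_0$.*

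1. *(Large data.) Let $v_0=\omega e^{F_0}\in\mathcal P$. There is $b_0$, depending only on $d,\sigma,n$ and $\|F_0\|_{k_0+1}$, such that for $b\ge b_0$ the solution with $u(1/b,x)=e^{ib|x|^2/2}v_0(x)$ is regular.*
2. *(Stability.) Let $u$ be regular, with $T$ as in Definition 1. If $G\in\mathcal X$ and $\|G\|_{k_0+1}$ is small enough, then the solution obtained by replacing $\psi(T)$ with $\psi(T)e^G$ is regular.*
3. *(Asymptotics.) Every regular solution has a unique profile $\varphi\in\mathcal P$ such that, uniformly in $x\in\mathbb R^d$ as $t\to\infty$,*
$$
u(t,x)=t^{-d/2}\exp\Big(\frac{i|x|^2}{2t}+i\Phi\big(t,\tfrac xt\big)\Big)\,\varphi\big(\tfrac xt\big)\,\big(1+O(t^{-\delta})\big). \tag{1.5}
$$
4. *(Wave operator.) The map $u\mapsto\varphi$ is a bijection from the regular solutions onto $\mathcal P$.*

In particular, regular solutions decay in $L^\infty$ at exactly the free rate $t^{-d/2}$. The initial time $1/b$ in part 1 only normalizes (1.5), since (1.1) is autonomous.

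The final-state problem can also be solved in the presence of vacuum. We call a Schwartz function $A\ge0$ *flat at vacuum* if $|\partial^\alpha A|\le C_{\alpha,\eta}A^{1-\eta}$ for all $\alpha$ and all $\eta\in(0,1)$. Examples are Gaussians and the bump function equal to $e^{-1/(1-|y|^2)}$ on the unit ball. For such $A$, the phase $\Phi$ is defined on $\{A>0\}$ by taking $a_0=\log A$.

**Theorem 2 (Profiles with vacuum).** *Let $d\ge1$, $0<\sigma<1/d$ and $0<\delta<\delta_0$. Let $\varphi=Ae^{iS_0}$, where $A$ is flat at vacuum and $S_0$ is real and smooth, with bounded derivatives of every positive order. Then (1.1) has a solution such that, as $t\to\infty$,*
$$
\Big\|u(t)-t^{-d/2}e^{i|x|^2/2t+i\Phi(t,x/t)}\varphi(x/t)\Big\|_{L^2}\lesssim t^{-\delta}.
$$

We do not prove asymptotic completeness for arbitrary $L^2$ data, and we make no uniqueness claim in Theorem 2. The defocusing sign is essential to both proofs.

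### 1.5 Outline

Section 2 contains a product inequality. Section 3 proves one energy estimate, which is used both forward and backward in time. Theorem 1 is deduced from it in Section 4. Section 5 proves Theorem 2 with a nonlinear version of the same energy.

## 2. Notation and product inequalities

### 2.1 Notation

We work on $\mathbb R^d$ with $\lambda=\langle y\rangle$. For an approximation argument we also work on the tori $(\mathbb R/\pi\Lambda\mathbb Z)^d$, $\Lambda\ge1$, with
$$
\lambda=\Big(1+\Lambda^2\sum_i\sin^2(y_i/\Lambda)\Big)^{1/2}.
$$
In both cases we set $\omega=\lambda^{-n}$. On the centered period cell $\lambda\approx\langle y\rangle$, and $|\partial^\alpha\lambda|\lesssim\lambda^{1-|\alpha|}$. Implicit constants may depend on $d,\sigma,n$ and on the number of derivatives, but never on $\Lambda$ or $\nu$.

### 2.2 Products

The scale-invariant Gagliardo–Nirenberg inequality and the Sobolev inequality on unit cubes give
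$$
\|\partial^\alpha h\|_{L^{2r/|\alpha|}}\lesssim\|h\|_r\quad(1\le|\alpha|\le r),\qquad
\|\partial^\alpha h\|_{L^\infty}\lesssim\|h\|_{|\alpha|+r}. \tag{2.1}
$$

**Lemma 2.** *Let $|\alpha_1|\le\dots\le|\alpha_p|$ with $\sum|\alpha_i|\ge r$. Let $j\ge\max\{2r,|\alpha_{p-1}|+r\}$ and $0\le w\le1$. Then*
$$
\Big\|w\prod_{i=1}^p\partial^{\alpha_i}h_i\Big\|_{L^2}\lesssim
\begin{cases}
\|w\,\partial^{\alpha_p}h_p\|_{L^2}\prod_{i<p}\|h_i\|_j,&|\alpha_p|\ge r,\\[2pt]
\prod_{i\le p}\|h_i\|_j,&|\alpha_p|<r .
\end{cases}
$$

*Proof.* In the first case, bound the lower factors in $L^\infty$ by (2.1). In the second, the $i$th factor lies in every $L^s$ with $2r/|\alpha_i|\le s\le\infty$. Since $\sum|\alpha_i|/2r\ge\frac12$, Hölder's inequality applies. $\square$

It follows that $\|\cdot\|_j$ is an algebra norm, up to a constant, for $j\ge2r$. Thus $\mathcal X$ is stable under products, derivatives and exponentials.

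The function $\log\omega$ is unbounded. However, $|\partial^\alpha\log\omega|\lesssim\lambda^{-|\alpha|}$ for $\alpha\ne0$, so its derivatives obey all the bounds used in Lemma 2, and we treat them as admissible factors. Likewise $\omega^{2\sigma}$, $\nabla\log\omega$ and $\Delta\omega/\omega$ are bounded in $\mathcal X$.

## 3. Energy estimates

### 3.1 A model computation

Linearize (1.3) and freeze the density. A perturbation $g=\xi+i\zeta$ then satisfies
$$
\partial_t\xi=-\frac{\Delta\zeta}{2t^2},\qquad \partial_t\zeta=\frac{\Delta\xi}{2t^2}-2\sigma t^{-\kappa}\rho^\sigma\xi .
$$
The natural energy is $\int|\nabla g|^2+4\sigma\theta^2\rho^\sigma\xi^2$. Its time derivative is the anti-damping term $8\sigma\theta\theta'\int\rho^\sigma\xi^2$.

As in [19], dividing by $\theta^2$ reverses the sign. The price is that $\nabla g$ is controlled only with the decaying weight $\theta^{-1}$, while the bound on $\xi$ degenerates where $\rho$ is small. An undegenerate bound on $\xi$, with fewer derivatives, is then recovered by integrating $\partial_t\xi=O(\theta/t^2)=O(\varepsilon)$.

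For variable $\rho$, the top-order energy must carry the weight $\rho$, as in the Euler–Korteweg and WKB estimates of [1, 3, 10]. We remove this weight one power of $\lambda$ at a time, at the cost of one derivative per power, as in [7].

### 3.2 The norm

Let $f=\log\omega+F=a+iS$ solve (1.3). Let $f^\sharp=\log\omega+F^\sharp=a^\sharp+iS^\sharp$ be a reference function, and write
$$
R=\mathcal R(f^\sharp),\qquad g=f-f^\sharp=\xi+i\zeta,\qquad\rho=e^{2a}.
$$

**Definition 2 (Norm of order $k$).** For $k\ge k_0$ put $m=m(k)=k-\lceil n\rceil-1$. For $m\le l\le k$ put $W_l=\lambda^{2\min\{n,k-l\}}$. For $|\alpha|=l$ define
$$
E_\alpha=\int W_l\,\rho\,\Big(\theta^{-2}|\nabla\partial^\alpha g|^2+4\sigma\nu\rho^\sigma|\partial^\alpha\xi|^2\Big)dy,
$$
and set
$$
N_k=[g]_m+\Big(\sum_{m\le|\alpha|\le k}E_\alpha\Big)^{1/2}.
$$

The weights $w_l=\omega W_l^{1/2}\le1$ are non-increasing in $l$, and $w_m=w_{m+1}=1$. Moreover,
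$$
\nabla W_k=0,\qquad |\nabla W_l|\lesssim (W_lW_{l+1})^{1/2}\le W_l\quad(l<k). \tag{3.1}
$$
When $a-\log\omega$ is bounded we have $\rho\approx\omega^2$. Then $N_k\lesssim[g]_{k+1}$, and for $m\le l\le k$,
$$
\begin{aligned}
&\|w_l\nabla^jg\|_{L^2}\lesssim\theta N_k\quad(r\le j\le l+1), &&\|g\|_{m+2}\lesssim\theta N_k,\\
&\|\nu^{1/2}\omega^\sigma w_l\nabla^j\xi\|_{L^2}\lesssim N_k\quad(r\le j\le l), &&\|\xi\|_m\le N_k .
\end{aligned}\tag{3.2}
$$

### 3.3 Statement and proof of the estimate

**Proposition 1.** *Let $0<\nu\le1$ and $1\le t_1<t_2$. Suppose that $F,F^\sharp\in C^1([t_1,t_2];\mathcal X)$ and*
$$
[F]_{m-1}+[F^\sharp]_{k+2}\le M\quad\text{on }[t_1,t_2]. \tag{3.3}
$$
*Then, with $C=C(M,k,d,\sigma,n)$,*
$$
N_k(t_2)\le N_k(t_1)+C\int_{t_1}^{t_2}\big(\varepsilon N_k+[R]_{k+1}\big)\,dt, \tag{3.4}
$$
$$
(\theta N_k)(t_1)\le(\theta N_k)(t_2)+C\int_{t_1}^{t_2}\theta\,\big(\varepsilon N_k+[R]_{k+1}\big)\,dt. \tag{3.5}
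$$

*Proof.* Write $N=N_k$ and $\mathcal B=\varepsilon N+[R]_{k+1}$.

*Step 1. The differentiated equation.* The difference satisfies
$$
\partial_tg-\frac i{2t^2}\big(\Delta g+2\nabla f^\sharp\cdot\nabla g+\nabla g\cdot\nabla g\big)+i\nu t^{-\kappa}e^{2\sigma a^\sharp}(e^{2\sigma\xi}-1)=-R. \tag{3.6}
$$
Introduce
$$
D=\partial_t+t^{-2}\nabla S\cdot\nabla,\qquad L=\rho^{-1}\operatorname{div}(\rho\nabla\,\cdot\,)=\Delta+2\nabla a\cdot\nabla .
$$
For $m\le l=|\alpha|\le k$, the function $g_\alpha=\partial^\alpha g=\xi_\alpha+i\zeta_\alpha$ solves
$$
Dg_\alpha=\frac i{2t^2}Lg_\alpha-2i\sigma\nu t^{-\kappa}\rho^\sigma\xi_\alpha+H,\qquad
H=\frac i{2t^2}Q-i\nu t^{-\kappa}P-\partial^\alpha R, \tag{3.7}
$$
where
$$
\begin{aligned}
Q&=\partial^\alpha\big(2\nabla f^\sharp\cdot\nabla g+\nabla g\cdot\nabla g\big)-2\nabla f\cdot\nabla g_\alpha,\\
P&=\partial^\alpha\big(e^{2\sigma a^\sharp}(e^{2\sigma\xi}-1)\big)-2\sigma\rho^\sigma\xi_\alpha .
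\end{aligned}
$$
Note that $P$ is real.

*Step 2. The remainder terms.* Each term below is a product of derivatives of total order between $r$ and $k+3$, with at least one factor from $g$. The second highest order is at most $(k+3)/2\le m-1-r$, so Lemma 2 applies with $j=m-1$.

We estimate exactly one factor by (3.2). This is the factor of highest order if it comes from $g$, and any factor from $g$ otherwise. By (3.3), each remaining factor costs a constant if it is a real part, and a constant times $\theta$ if it is an imaginary part. There are three cases.

- The terms of $\nabla Q$ are bilinear, with at most $l+1$ derivatives on $g$ and at most $l+2$ on $f^\sharp$. Hence $\|w_l\nabla Q\|_{L^2}\lesssim\theta^2N$.
- Each term of $\operatorname{Im}Q$ is the product of one real part and one imaginary part, with at most $l$ derivatives on $g$. Hence $\|\nu^{1/2}\omega^\sigma w_l\operatorname{Im}Q\|_{L^2}\lesssim\theta N$.
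- Each term of $\nabla P$ is a product of derivatives of $a^\sharp$ and $\xi$, with at most $l$ derivatives on any factor $\xi$, times a coefficient of size $O(\omega^{2\sigma})$. If no derivative of $\xi$ occurs, the term contains the factor $e^{2\sigma\xi}-1=O(N)$. Hence $\|\nu w_l\nabla P\|_{L^2}\lesssim N$.

Since $\theta/t^2=t^{-\kappa}/\theta=\varepsilon$, these bounds give
$$
\theta^{-1}\|w_l\nabla H\|_{L^2}+\|\nu^{1/2}\omega^\sigma w_l\operatorname{Re}H\|_{L^2}\lesssim\mathcal B. \tag{3.8}
$$

*Step 3. The energy identity.* By (1.3), $\frac d{dt}\int\rho h=\int\rho\,Dh$ and $D\rho^\sigma=-\sigma t^{-2}\rho^\sigma\Delta S$. Also $D\nabla=\nabla D-t^{-2}\nabla^2S\,\nabla$. Write $W=W_l$ and $E_\alpha=\int\rho We$. We differentiate $E_\alpha$, insert (3.7), and integrate by parts in the contributions of its first two terms. This is legitimate because $g_\alpha\in H^\infty$.

The term containing $iW|Lg_\alpha|^2$ has zero real part. The gradient part of the energy produces
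$$
4\sigma\nu t^{-\kappa}\theta^{-2}\int\rho^{1+\sigma}W\xi_\alpha L\zeta_\alpha ,
$$
and the potential part produces $-4\sigma\nu t^{-2}\int\rho^{1+\sigma}W\xi_\alpha L\zeta_\alpha$. These two terms cancel. We are left with
$$
\frac{dE_\alpha}{dt}=-\frac{2\theta'}{\theta}\int\rho W\theta^{-2}|\nabla g_\alpha|^2+I_1+I_2+I_3+I_4, \tag{3.9}
$$
where
$$
\begin{aligned}
I_1&=t^{-2}\int\rho\,\Big(e\,\nabla S\cdot\nabla W-2\theta^{-2}W\,\nabla^2S(\nabla g_\alpha,\nabla\bar g_\alpha)-4\sigma^2\nu W\rho^\sigma\xi_\alpha^2\,\Delta S\Big),\\
I_2&=t^{-2}\theta^{-2}\operatorname{Im}\int\rho\,(\nabla W\cdot\nabla\bar g_\alpha)\,Lg_\alpha,\\
I_3&=4\sigma\nu t^{-2}\int\rho^{1+\sigma}\xi_\alpha\,\nabla W\cdot\nabla\zeta_\alpha,\\
I_4&=2\int\rho W\Big(\theta^{-2}\operatorname{Re}(\nabla\bar g_\alpha\cdot\nabla H)+4\sigma\nu\rho^\sigma\xi_\alpha\operatorname{Re}H\Big).
\end{aligned}
$$

Since $|\nabla S|+|\nabla^2S|\lesssim\theta$ and $\rho\lesssim1$, we have $|I_1|+|I_3|\lesssim\varepsilon E_\alpha$.

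The integral $I_2$ vanishes for $l=k$. For $l<k$, (3.1) lets us estimate $\nabla^2g_\alpha$ by the energies of order $l+1$. As $\nabla a$ is bounded, this gives $|I_2|\lesssim t^{-2}E_\alpha^{1/2}N$.

Finally, $|I_4|\lesssim E_\alpha^{1/2}\mathcal B$ by (3.8).

The first term on the right of (3.9) lies between $-2(\theta'/\theta)E_\alpha$ and $0$. Therefore $\mathcal E=(\sum E_\alpha)^{1/2}$ satisfies, in the integrated sense,
$$
\mathcal E'\le C\mathcal B,\qquad(\theta\mathcal E)'\ge-C\theta\mathcal B. \tag{3.10}
$$

*Step 4. Lower-order bounds by integration in time.* The real part of (3.6) is
$$
D\xi=-t^{-2}\big(\nabla\zeta\cdot\nabla a^\sharp+\tfrac12\Delta\zeta\big)-\operatorname{Re}R. \tag{3.11}
$$
By (3.2), the right side is $O(\mathcal B)$ in the norm $\|\cdot\|_m$. For $r\le|\alpha|\le m$, the rule of Step 2 gives
$$
\big\|[\partial^\alpha,\nabla S\cdot\nabla]\xi\big\|_{L^2}\lesssim\theta N,
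$$
because $\xi$ carries at most $m$ derivatives and $\zeta$ at most $m+1$. We integrate along characteristics for the $L^\infty$ norm, and use $|\Delta S|\lesssim\theta$ for the $L^2$ norms. This yields $\big|\frac d{dt}\|\xi\|_m\big|\lesssim\mathcal B$.

The same rule, applied to the imaginary part of (3.6), gives
$$
\|\partial_t\zeta\|_m\lesssim t^{-2}\theta^2N+t^{-\kappa}N+\theta[R]_{k+1}\lesssim\theta\mathcal B .
$$
Since $\theta$ is increasing, $[g]_m$ also satisfies the two inequalities (3.10). Adding them to those for $\mathcal E$ proves (3.4) and (3.5). $\square$

**Remark 2 (Higher derivatives).** We have $m(k+1)-1=m(k)$. Suppose that every $[F^\sharp]_j$ is bounded. Then a bound on $N_k$ supplies the hypothesis (3.3) for $k+1$, and (3.4)–(3.5) are linear in $N_{k+1}$ with the integrable coefficient $C\varepsilon$. A continuity argument is therefore needed only for $k=k_0$. All higher orders follow from Gronwall's inequality on the same time interval.

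## 4. Modified scattering for non-vanishing solutions

### 4.1 Local existence

The choice $f^\sharp=\log\omega$ has a purely imaginary residual of size $O(t^{-\kappa})$ in $\mathcal X$. Thus
$$
[\mathcal R(\log\omega)]_j\lesssim\varepsilon\quad\text{for every }j. \tag{4.1}
$$

**Lemma 3.** *Let $t_1\ge1$ and $F_1\in\mathcal X(\mathbb R^d)$. The solution of (1.2) with $\psi(t_1)=\omega e^{F_1}$ has the form $\omega e^F$, with $F\in C^1(I;\mathcal X)$, on a neighborhood $I$ of $t_1$ in $[1,\infty)$. This representation continues in either time direction as long as $[F]_{m(k_0)-1}$ stays bounded.*

*Proof.* Take a smooth $\chi$ supported in $(-\frac\pi2,\frac\pi2)^d$ and equal to $1$ near $0$. On the torus of period $\pi\Lambda$, prescribe $F(t_1)=\chi(y/\Lambda)F_1$. These data are bounded in $\mathcal X$ uniformly in $\Lambda$.

On a torus, the usual $H^j$ contraction argument and Moser's inequality give a smooth solution for as long as $\psi$ and $1/\psi$ remain bounded. Apply Proposition 1 with $f^\sharp=\log\omega$. By (4.1) and continuity, $N_{k_0}$ is bounded for $|t-t_1|\le\tau$, $t\ge1$. Here $\tau>0$ depends only on upper bounds for $t_1$ and $\|F_1\|_{k_0+1}$. By Remark 2, $F$ is bounded in $\mathcal X$ on this interval, uniformly in $\Lambda$. By the equation, so are its time derivatives.

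As $\Lambda\to\infty$, a subsequence converges locally in $C^\infty$, and the bounds pass to the limit. The limit $\psi=\omega e^F$ is bounded and continuous in $L^2$, so it is the solution of [21].

Now suppose $[F]_{m(k_0)-1}$ is bounded on a bounded interval. Proposition 1 on $\mathbb R^d$ and Remark 2 bound $\|F\|_{k_0+1}$ there, and the construction can be restarted with a uniform $\tau$. $\square$

### 4.2 Proof of Theorem 1

*Step 1. Large data.* The function $\tilde\psi(t,y)=b^{d/2}\psi(t/b^2,by)$ solves (1.2) with $\nu=b^{\kappa-2}\le1$, and $\tilde\psi(b)=v_0$. Apply Proposition 1 to $\tilde\psi$ with $f^\sharp=\log\omega$.

We have $N_{k_0}(b)\le C_0$, where $C_0$ depends only on $\|F_0\|_{k_0+1}$. While $N_{k_0}\le C_0+1$, (3.4) and (4.1) give
$$
N_{k_0}(t)\le C_0+C\int_b^\infty\varepsilon\,dt\le C_0+C'b^{-\kappa/2}.
$$
For large $b$ this is at most $C_0+\frac12$. By Lemma 3 the bound holds on $[b,\infty)$, and by Remark 2 every $N_k$ is bounded there. Since $\log(\langle y/b\rangle/\langle y\rangle)\in\mathcal X$, undoing the scaling shows that $u$ is regular. This proves part 1.

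*Step 2. Stability.* Take the given regular solution as $f^\sharp$, so that $R=0$. While $N_{k_0}\le1$, (3.4) gives
$$
N_{k_0}(t)\lesssim N_{k_0}(T)\lesssim\|G\|_{k_0+1}.
$$
For small $G$ this closes the continuity argument. Lemma 3 and Remark 2 prove part 2.

*Step 3. Asymptotics.* Let $u$ be regular. In this step, $O(\cdot)$ refers to every norm $\|\cdot\|_j$, so a loss of derivatives is harmless.

By (1.3), $\partial_ta=O(\varepsilon)$ and $\partial_tS=O(t^{-\kappa})$. Hence $a$ converges to some $a_0\in\log\omega+\mathcal X$, and $S=O(t^{1-\kappa})$.

Let $f^\sharp$ be the function (1.4) built from $a_0$ with $S_0=0$. Then $\xi\to0$. Put $p_*=1-\frac\kappa2+\delta<1$. Suppose that, for some $0\le p\le p_*$,
$$
\xi=O(t^{-p}),\qquad\zeta=O(t^{1-p}). \tag{4.2}
$$
This is true for $p=0$. The imaginary part of (3.6) and Lemma 1 give
$$
\partial_t\zeta=O(t^{-\kappa-p}+t^{-1-\delta}). \tag{4.3}
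$$
Thus $\zeta=O(t^{1-p'})$ with $p'=\min\{p+\kappa,p_*\}$. By (3.11) and Lemma 1, $\partial_t\xi=O(t^{-1-p'})$. Integrating from infinity gives (4.2) with $p'$ in place of $p$.

After finitely many repetitions we reach $p=p_*$. Then (4.3) is $O(t^{-1-\delta})$, so $\zeta=S_0+O(t^{-\delta})$ for some real $S_0\in\mathcal X$. With $\varphi=e^{a_0+iS_0}$ we have shown that
$$
\theta\,[f-f^\varphi]_j\lesssim t^{-\delta}\quad\text{for every }j. \tag{4.4}
$$
This implies (1.5). The profile is unique, because (1.5) determines first $|\varphi|$, then $\Phi$, and then $\varphi$. This proves part 3.

*Step 4. Injectivity.* Let two regular solutions have the same profile. After adding a constant in $2\pi i\mathbb Z$ to one logarithm, both satisfy (4.4) with the same $f^\varphi$. Use one of them as $f^\sharp$. Then $R=0$ and $\theta N_{k_0}\to0$. By (3.5) and Gronwall's inequality,
$$
(\theta N_{k_0})(t_1)\lesssim(\theta N_{k_0})(t_2)\to0\qquad\text{as }t_2\to\infty .
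$$
The solutions agree at time $t_1$, and hence at all times.

*Step 5. Surjectivity.* Given $\varphi\in\mathcal P$, take $f^\sharp=f^\varphi$. For large $T'$, solve backward in time from $f(T')=f^\varphi(T')$. While $N_{k_0}\le1$, (3.5) and Lemma 1 give $\theta N_{k_0}\le Ct^{-\delta}$, with $C$ independent of $T'$.

Hence there is $T$, independent of $T'$, such that this bound holds on $[T,T']$. By Remark 2, $\theta N_k\le C_kt^{-\delta}$ on $[T,T']$ for every $k\ge k_0$.

Let $T'\to\infty$ along a subsequence, as in Lemma 3. The limit is a solution on $[T,\infty)$ satisfying (4.4), so it is regular and has profile $\varphi$. It extends to all times by [21]. This proves part 4. $\square$

## 5. Profiles with vacuum states

We now prove Theorem 2. Higher derivatives are no longer available, so we use a nonlinear form of $\theta^2E_\alpha$ at order zero. It is a modulated energy of the kind used for semiclassical limits in [16, 1]. We write $t^{p+}$ for a bound by $C_\eta t^{p+\eta}$ valid for every $\eta>0$.

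*Step 1. A non-vanishing approximate solution.* Fill the vacuum with a small, time-dependent density:
$$
\varpi=t^{-4/\sigma}\langle y\rangle^{-2d},\qquad\rho_0=A^2+\varpi,\qquad a_0(t)=\tfrac12\log\rho_0,\qquad q=\varpi/\rho_0\le1 .
$$
Flatness gives $|\partial^\alpha A^2|\lesssim A^{2-\eta}$. Also $\rho_0\ge A^{2-2\eta}\varpi^\eta$, and $A\langle y\rangle^{2d}$ is bounded. It follows that, for $\alpha\ne0$,
$$
|\partial^\alpha a_0|\lesssim t^{0+},\qquad|\partial^\alpha q|\lesssim t^{0+}q,\qquad\partial_ta_0=-\frac{2q}{\sigma t}.
$$

By induction, each of $c_j,s_j,a_j$ with $j\ge1$ is a finite sum of products of a power $\rho_0^{\sigma i}$, $i\ge1$, and derivatives of $a_0$. These coefficients and their spatial derivatives are therefore $O(t^{0+})$ in $L^\infty$. Their time derivatives, with any number of spatial derivatives, are $O(t^{-5+})$, because
$$
\rho_0^\sigma q\le\varpi^\sigma\le t^{-4}. \tag{5.1}
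$$

Define $f^\sharp=a+iS$ by (1.4), using $a_0(t)$. In this section $\psi^\sharp=e^{f^\sharp}$ and $\rho=e^{2a}$, and the operators $D$ and $L$ are formed from $f^\sharp$. Then $\rho\approx\rho_0$ and $|\nabla f^\sharp|+|\nabla^2f^\sharp|\lesssim t^{1-\kappa+}$.

The cancellations in the proof of Lemma 1 are pointwise identities. They give
$$
R:=\mathcal R(f^\sharp)=-\frac{2q}{\sigma t}+R',\qquad\theta|\operatorname{Re}R'|+|R'|+|\nabla R'|\lesssim t^{-1-\delta}. \tag{5.2}
$$

On $\{A>0\}$ we have $a_0(t)\to\log A$ pointwise, together with all derivatives. Integrating $\partial_tc_j$ from infinity shows that the phases built from $a_0(t)$ and from $\log A$ differ by $O(t^{-2})$, uniformly on that set. Moreover $\|\rho_0^{1/2}-A\|_{L^2}\le\|\varpi^{1/2}\|_{L^2}\lesssim t^{-2}$. Consequently
$$
\|\psi^\sharp-\varphi e^{i\Phi}\|_{L^2}\lesssim t^{-\kappa+},\qquad\|q\psi^\sharp\|_{L^2}\lesssim t^{-2}. \tag{5.3}
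$$

*Step 2. The energy identity.* Let $\psi$ solve (1.2) with $\psi(T')=\psi^\sharp(T')\in H^2$. Its $L^2$ norm is bounded independently of $T'$.

We use the persistence of $H^2$ regularity for subcritical $C^1$ nonlinearities [14, 5], in the nonautonomous form considered in [6] and [5, §4.11]. In the variable $s=-1/t$, equation (1.2) is the usual Schrödinger equation with a smooth time-dependent coupling. Hence $\psi\in C([1,T'];H^2)\cap C^1([1,T'];L^2)$, which justifies the following calculations.

Put $h=\psi/\psi^\sharp$ and
$$
\Pi(z)=\frac{z^{1+\sigma}-1}{1+\sigma}-(z-1)\ge0 .
$$
Since $0<\sigma<1$, inspection near $z=0$, $1$ and $\infty$ gives
$$
\Pi'(z)^2\lesssim\Pi(z),\qquad|z-1|\lesssim\Pi(z)^{1/2}+\Pi(z). \tag{5.4}
$$
Below, $\Pi$ and $\Pi'$ are evaluated at $|h|^2$. The quotient satisfies
$$
Dh=\frac i{2t^2}Lh-it^{-\kappa}\rho^\sigma\Pi'h-Rh,
$$
and $\partial_t\rho+t^{-2}\operatorname{div}(\rho\nabla S)=2\rho\operatorname{Re}R$. Define
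$$
\mathcal H=\int\rho|\nabla h|^2+2\theta^2\int\rho^{1+\sigma}\Pi,\qquad\mathcal D=\|\psi-\psi^\sharp\|_{L^2}.
$$

We differentiate $\mathcal H$ as in Step 3 of Proposition 1. The two terms $\pm2t^{-\kappa}\int\rho^{1+\sigma}\Pi'\operatorname{Im}(\bar hLh)$ cancel, and so do the two terms $\pm2\int\rho|\nabla h|^2\operatorname{Re}R$. Using $(1+\sigma)\Pi(z)-z\Pi'(z)=-\sigma(z-1)$, we obtain
$$
\begin{aligned}
\mathcal H'={}&4\theta\theta'\int\rho^{1+\sigma}\Pi-2t^{-2}\int\rho\,\nabla^2S(\nabla h,\nabla\bar h)-2\sigma t^{-\kappa}\int\rho^{1+\sigma}\Pi\,\Delta S\\
&-2\operatorname{Re}\int\rho\,h\,\nabla\bar h\cdot\nabla R-4\sigma\theta^2\int\rho^\sigma(|\psi|^2-\rho)\operatorname{Re}R .
\end{aligned}\tag{5.5}
$$

*Step 3. Bounds backward in time.* The first term in (5.5) is nonnegative. The next two are $O(t^{-1-\kappa+}\mathcal H)$.

The fourth term is at most $2\mathcal H^{1/2}\|\psi\nabla R\|_{L^2}$ in absolute value. By (5.2) and (5.3),
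$$
\|\psi\nabla R\|_{L^2}\lesssim t^{-1-\delta}+t^{-1+}\mathcal D .
$$

In the last term, the contribution of $R'$ is $O\big(t^{-1-\delta}(\mathcal H^{1/2}+\mathcal H)\big)$ by (5.2) and (5.4). The contribution of $q$ is $O(t^{-3}\mathcal D)$, by (5.1) and the bound $\||\psi|^2-\rho\|_{L^1}\lesssim\mathcal D$.

Next subtract the equations for $\psi$ and $\psi^\sharp$. The real potential $|\psi|^{2\sigma}$ does not change the $L^2$ norm of the difference. Hence, by (5.2)–(5.4),
$$
|\mathcal D'|\le t^{-\kappa}\|\rho^{\sigma+1/2}\Pi'\|_{L^2}+\|R\psi^\sharp\|_{L^2}\lesssim\varepsilon\,\mathcal H^{1/2}+t^{-1-\delta}.
$$
This is again a lower-order bound recovered by integration in time.

Since $\delta<\kappa/2$, the quantity $Y=\mathcal H+t^\delta\mathcal D^2$ satisfies
$$
Y'\ge-Ct^{-1-\delta/4}\,Y-Ct^{-1-\delta/2}\,Y^{1/2},\qquad Y(T')=0 .
$$
Gronwall's inequality gives $Y\lesssim t^{-\delta}$ on $[1,T']$, uniformly in $T'$. In particular,
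$$
\mathcal D\lesssim t^{-\delta},\qquad\|\nabla\psi\|_{L^2}\le\mathcal H^{1/2}+\|\nabla f^\sharp\|_{L^\infty}\|\psi\|_{L^2}\lesssim t^{1-\kappa+}.
$$

*Step 4. The limit $T'\to\infty$.* On bounded time intervals the solutions are bounded in $L^\infty H^1$, and their time derivatives are bounded in $L^\infty H^{-1}$. A subsequence converges in $C_{\rm loc}([1,\infty);L^2_{\rm loc})$, and weakly in $H^1$ at each time.

The limit solves (1.2) and belongs to $C([1,\infty);L^2)\cap L^\infty_{\rm loc}([1,\infty);H^1)$. It therefore corresponds to a solution of (1.1) in the class of [21]. By lower semicontinuity, $\|\psi-\psi^\sharp\|_{L^2}\lesssim t^{-\delta}$. Together with (5.3), this proves Theorem 2. $\square$
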